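\documentclass{article}

\usepackage{amsmath, mathrsfs, amssymb, amsthm, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sL}{\mathscr{L}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\title{Linear lattices do not form a variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lattice is linear if it is isomorphic to a lattice of pairwise permuting equivalence relations. A question going back to J\'onsson's work in the 1950s asks whether the linear lattices can be defined by identities. We show that they cannot. Over any field there is a lattice of subspaces of a finite dimensional vector space with a homomorphic image that is not linear, and over a finite field both lattices are finite. The construction also shows that no variety is formed by the lattices embeddable in normal subgroup lattices, in submodule lattices over a given non-trivial ring, or in complemented modular lattices. By an ultraproduct argument none of these classes is finitely axiomatizable relative to the variety it generates. We also show that axioms in finitely many variables do not suffice.
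\end{abstract}

\section{Introduction}
Every lattice can be realized as a lattice of equivalence relations on a set \cite{Whi46}. Meets are then intersections, but the join of $\theta$ and $\phi$ is in general the union of all their alternating products. J\'onsson \cite{Jon53} proved that a lattice is modular exactly when it has a realization in which $\theta\vee\phi=\theta\circ\phi\circ\theta$ throughout. The lattices of classical algebra do better than this.

\begin{definition}[Linear lattice]
A \emph{lattice of permuting equivalences} on a set $X$ is a lattice of equivalence relations on $X$ in which $\theta\wedge\phi=\theta\cap\phi$ and $\theta\vee\phi=\theta\circ\phi=\phi\circ\theta$ for all members $\theta,\phi$. A \emph{representation} of a lattice is an isomorphism onto a lattice of permuting equivalences (this is J\'onsson's \emph{type 1}). A lattice with a representation is \emph{linear}.
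\end{definition}

\begin{example}\label{E;cosets}
Sending a normal subgroup of a group to its coset relation is a representation of the lattice of normal subgroups. So if $R$ is a ring with unit, and $\sL(R)$ is the class of lattices that embed in the submodule lattice of some $R$-module, then every member of $\sL(R)$ is linear.
\end{example}

Modularity is not enough for linearity, as linear lattices also satisfy the Arguesian identity \cite{Jon53}. This in turn is not enough. Haiman found stronger identities that hold in all linear lattices, constructed Arguesian lattices that violate them, and deduced that no finite set of axioms defines the class \cite{Hai85,Hai91}. On the other hand, an infinite set of universal Horn sentences does define it \cite{Jon59}. This leaves the question of whether an infinite set of \emph{identities} would do, or equivalently whether every homomorphic image of a linear lattice is linear. The question goes back to J\'onsson \cite{Jon53,Jon59} (see also \cite{Hai85,Rot97}), and to our knowledge it has remained open.

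Haiman's lattices cannot settle it, precisely because they violate identities. There are two related negative results. Some of the classes $\sL(R)$, with $R$ of prime power characteristic, are known not to be varieties, because distinct classes of this kind can satisfy the same identities \cite{HutCze78,CzeHut96}. The lattices that witness this are lattices of submodules, however, and so are linear. Also, the algebras of arbitrary binary relations under composition, converse, intersection and identity do not form a variety \cite{AndBre95}. Our main result is the following.

\begin{theorem}\label{T;main}
Let $K$ be a field. There is a lattice $L$ of subspaces of a finite dimensional $K$-vector space, and a homomorphic image $M$ of $L$, such that $M$ is not linear and does not embed in any complemented modular lattice. If $K$ is finite then so are $L$ and $M$.
\end{theorem}

Our construction resembles the scheme used by Egrot for representable posets \cite[section 4]{Egr16}, which is also that of Haiman's non-finite axiomatizability theorem. One builds structures whose obstructions to representability involve more and more elements, so that the obstruction is absent from an ultraproduct. Here locality does a second job. We build a lattice $L$ of subspaces with a family of partial homomorphisms into a subspace lattice. Every small subset of $L$ lies in the domain of one of them, and their kernels agree where the domains overlap. Being a congruence is a condition on only three elements at a time, so the kernels combine to give a congruence of $L$. We arrange that the quotient nevertheless has no representation.

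In section \ref{S;reps} we show that, in the presence of a frame, representations respect existential definitions with few variables. In section \ref{S;local} we recall a system of linear equations that is locally solvable but has no solution. In section \ref{S;image} we combine two copies of this system to prove theorem \ref{T;main}. Finally, in section \ref{S;ultra} we use ultraproducts to show that infinitely many axioms must be added to the identities of linear lattices, and we refine this to infinitely many variables.

\section{Representations for lattices with frames}\label{S;reps}
In this section $n\geq 3$, and $V$ is an abelian group.

\begin{definition}[Frame]
Let $G$ be an abelian group, and let $i\neq j$ be in $\{1,\dots,n\}$. We define subgroups of $G^n$ by
\begin{align*}
A_i&=\{x: x_l=0\text{ for all }l\neq i\},\\
C_{ij}&=\{x: x_i+x_j=0,\text{ and }x_l=0\text{ for all }l\neq i,j\},\\
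H_i&=\{x:x_i=0\}=\textstyle\sum_{l\neq i}A_l.
\end{align*}
The $A_i$ and $C_{ij}$ form the \emph{frame} of $G^n$. We use the same symbols for every $G$.
\end{definition}

Fix a lattice $L$ of subgroups of $V^n$ that contains the frame. Let $h$ be a homomorphism from $L$ onto a lattice of permuting equivalences on a non-empty set $X$. We say $h$ is \emph{reduced} if $h(0)$ is equality and $h(V^n)=X\times X$.

\begin{lemma}\label{L;reduced}
If $h(W)\neq h(0)$ for some $W\in L$, then there is a reduced homomorphism $h'$ on $L$, whose kernel contains that of $h$, with $h'(W)\neq h'(0)$.
\end{lemma}
\begin{proof}
Take $(x,y)\in h(W)\setminus h(0)$. Restrict all the relations to the $h(V^n)$-class of $x$, and factor this class by $h(0)$. Both steps preserve intersections and products of relations in the image of $h$, and $x$ and $y$ remain distinct.
\end{proof}

The next lemma is a coordinatization result of a familiar kind (compare \cite{Her87}). We include a proof of the form we need.

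\begin{lemma}\label{L;coord}
Suppose $h$ is reduced. Then $X$ can be identified with $G^n$, for an abelian group $G$, so that:
\begin{enumerate}
\item $h$ sends each member of the frame of $V^n$ to the coset relation of the corresponding subgroup of $G^n$,
\item if $W\in L$ and $W\subseteq H_n$, then $h(W)$ is the coset relation of a subgroup of $G^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X_i=X/h(H_i)$. The natural map $X\to X_1\times\dots\times X_n$ is injective because $\bigcap_i H_i=0$. For $i>1$ we have $h(H_1\cap\dots\cap H_{i-1})\circ h(H_i)=X\times X$, so we can prescribe the entries of a point one after another, and the map is also surjective. We identify $X$ with the product. Then $h(A_i)$ relates the tuples that agree outside position $i$, and $h(A_i+A_j)$ relates those that agree outside $\{i,j\}$.

Let $C$ be the sum of all the $C_{ij}$, which consists of the tuples with sum zero. Let $G=X/h(C)$ and let $\sigma\colon X\to G$ be the quotient map. As $C\cap A_i=0$ and $C+A_i=V^n$, the map $\sigma$ is a bijection in each variable when the others are fixed.

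We claim that if $x$ and $y$ agree outside $\{i,j\}$, then whether $\sigma(x)=\sigma(y)$ depends only on their entries at $i$ and $j$. As $C\cap(A_i+A_j)=C_{ij}$, the equation holds if and only if $(x,y)\in h(C_{ij})$. Suppose it holds, and let $x'$ differ from $x$ only at some $l\neq i,j$. Since $h(A_l)$ and $h(C_{ij})$ permute, there is $y'$ with $(x',y')\in h(C_{ij})$ and $(y',y)\in h(A_l)$. So $y'_l=x'_l$, and $y'$ agrees with $y$ elsewhere. Changing one entry at a time proves the claim.

Fix $o\in X$ and write $0$ for $\sigma(o)$. Identify each $X_i$ with $G$ by varying the $i$th entry of $o$ and applying $\sigma$. Then $\sigma(0,\dots,0,x,0,\dots,0)=x$ wherever $x$ is placed. By the claim, replacing $(x,0)$ by $(0,x)$ in any two positions of any tuple leaves $\sigma$ unchanged. Define $x+y=\sigma(x,y,0,\dots,0)$. As $n\geq 3$, such replacements can carry $x$ and $y$ to any two positions, in either order. So $+$ is commutative and, by the claim again, replacing $(x,y)$ by $(x+y,0)$ in any two positions leaves $\sigma$ unchanged. Hence
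\[(x+y)+z=\sigma(x,y,z,0,\dots,0)=x+(y+z).\]
The element $0$ is neutral, and inverses exist because $\sigma$ is bijective in each variable. So $G$ is an abelian group and $\sigma$ is summation, which gives 1.

For 2, let $(x,y)\in h(W)$, and let $t\in G^n$ belong to $D$, where $D$ is $A_n$ or one of the $C_{in}$. As $h(D)$ and $h(W)$ permute, there is $t'\in D$ with $(x+t,y+t')\in h(W)$. Related tuples have equal last entries, so $t_n=t'_n$, and thus $t=t'$. Such elements $t$ generate $G^n$. So $h(W)$ is invariant under all translations, and is therefore a coset relation.
\end{proof}

\begin{definition}[Short formula]
An \emph{$L$-relation} is a subgroup $\rho$ of $V^r$, with $1\leq r<n$, such that $\rho\times\{0\}^{n-r}\in L$. We identify $\rho$ with this member of $L$. A \emph{short formula} is a conjunction of atomic formulas $\rho(v_1,\dots,v_r)$, possibly preceded by existential quantifiers, that has fewer than $n$ variables in all, at least one of them free. Here each $\rho$ is an $L$-relation, and the variables within each atomic formula are distinct.
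\end{definition}

When $h$ is reduced, lemma \ref{L;coord} associates with each $L$-relation $\rho\subseteq V^r$ the subgroup $\widehat\rho\subseteq G^r$ whose coset relation is $h(\rho)$. For a short formula $\phi$ we write $\phi(V)$ for its solution set in $V$, and $\phi(G)$ for its solution set in $G$ when each $\rho$ is interpreted as $\widehat\rho$.

\begin{theorem}\label{T;transfer}
Let $\phi$ be a short formula. Then $\phi(V)$ is an $L$-relation, and if $h$ is reduced then $\widehat{\phi(V)}=\phi(G)$. Moreover, for $2\leq r<n$ the equation $v_1+\dots+v_r=0$ defines an $L$-relation $\rho$, and $\widehat\rho$ is defined in $G$ by the same equation.
\end{theorem}
\begin{proof}
Let $W$ be a subgroup of $V^n$ or of $G^n$. If $W\subseteq H_j$, then $(W+C_{ij})\cap H_i$ is the result of moving the $i$th entry of every tuple of $W$ to the unused position $j$, and $W+A_j$ is the result of letting the $j$th entry be arbitrary. For any $W$, the subgroup $(W+A_j)\cap H_j$ is the result of replacing the $j$th entry by $0$.

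A relation with fewer than $n$ arguments always leaves a position unused, so the first operation can place its arguments in any distinct positions we like. The second operation adds dummy variables, intersection gives conjunction, and the third operation gives existential quantification. So $\phi(V)$ is the value of a lattice term at the frame and the relations $\rho$ occurring in $\phi$, and $\phi(G)$ is the value of the same term at the frame and the relations $\widehat\rho$. The first statement follows, as $h$ is a homomorphism and passing to coset relations is a lattice embedding. For the second, the relation in question is $C_{12}+\dots+C_{1r}$ in both groups.
\end{proof}

\section{Locally solvable systems of equations}\label{S;local}
The material here is standard. Systems of this kind go back to Tseitin \cite{Tse68}, and their local solvability underlies the constructions of Cai, F\"urer and Immerman \cite{CFI92} and of Feder and Vardi \cite{FedVar98}.

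Fix a field $K$ and an integer $m\geq 2$. Let $\Gamma$ be the $m\times m$ grid graph, with vertex set $\{1,\dots,m\}^2$ and edge set $E$. Let $E_u$ be the set of edges at the vertex $u$, so $2\leq|E_u|\leq 4$. Let $k_u=1$ for $u=(1,1)$, and let $k_u=0$ for all other $u$. For $a\in K^E$, the \emph{equation at $u$} is
\[\sum_{e\in E_u}a_e=k_u.\]
Define $\sgn(i,j)=(-1)^{i+j}$. The ends of each edge have opposite signs, so for any elements $y_e$ of an abelian group we have
\begin{equation}\label{E;signs}
\sum_u\sgn(u)\sum_{e\in E_u}y_e=0,\qquad\text{while}\qquad\sum_u\sgn(u)k_u=1.
\end{equation}
In particular the equations have no common solution. We say $a$ has its \emph{defect at $u$} if it satisfies all the equations except the one at $u$.

Let $F\subseteq E$ with $|F|<m$. Then some row and some column of $\Gamma$ contain no edge of $F$. Every such row meets every such column, so they all lie in one component of the graph obtained by deleting $F$. We call this component $B(F)$.

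\begin{definition}[$F$-good]
For $F\subseteq E$ with $|F|<m$, we say $a\in K^E$ is \emph{$F$-good} if it has its defect at a vertex of $B(F)$.
\end{definition}

\begin{lemma}\label{L;good}
Let $F\subseteq F'\subseteq E$ with $|F'|<m$.
\begin{enumerate}
\item There is an $F'$-good assignment, and every such assignment is $F$-good.
\item If $a$ is $F$-good and $u\in B(F)$, then some assignment with its defect at $u$ agrees with $a$ on $F$. In particular, some $F'$-good assignment agrees with $a$ on $F$.
\item If $E_u\subseteq F$ then every $F$-good assignment satisfies the equation at $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
The zero assignment has its defect at $(1,1)$. If $a$ has its defect at $u$, and the edge $e$ joins $u$ to $u'$, then changing $a_e$ so that the equation at $u$ holds moves the defect to $u'$. So the defect can be moved along any path, changing values only on that path. This gives 1 and 2, since $\Gamma$ is connected, $B(F)$ is connected by edges outside $F$, and $B(F')\subseteq B(F)$. In 3, deleting $F$ isolates $u$, so $u\notin B(F)$.
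\end{proof}

\section{A homomorphic image with no representation}\label{S;image}
From now on $n=30$ and $m>6n$. We keep the notation of section \ref{S;local}.

Let $I$ be the disjoint union of $\{0\}$, $E$ and $E\times E$, linearly ordered in any way that puts $0$ first. We write $ef$ for $(e,f)$. Define $V=\bigoplus_{s\in I}V_s$, where
\begin{itemize}
\item $V_0=K$,
\item $V_e=K^2$, with coordinates $(\tau_e,\gamma_e)$,
\item $V_{ef}=K^3$, with coordinates $(\alpha_{ef},\tau_{ef},\gamma_{ef})$.
\end{itemize}
We regard the coordinates as linear functionals on $V$ that vanish on the other summands. We write $V_{\leq s}=\bigoplus_{t\leq s}V_t$, and similarly $V_{<s}$. Linear maps on $V$ act entrywise on $V^n=V\otimes K^n$. Such a map \emph{preserves} a subspace if it sends it into itself, and is \emph{diagonal} if it preserves every $V_s$.

\begin{definition}[Stable]
A subspace of $V^n$ is \emph{stable} if it is preserved by every linear map on $V$ that sends each $V_s$ into $V_{<s}$.
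\end{definition}

Sums and intersections of stable subspaces are stable. The point of the definition is that a stable subspace is sensitive to at most $n$ blocks of a diagonal map, however large $m$ may be. Given a stable $W$ and $s\in I$, let $U_s\subseteq K^n$ be spanned by the vectors $(\lambda(w_1),\dots,\lambda(w_n))$, where $w\in W$ and $\lambda$ is a functional that vanishes on $V_t$ for all $t\neq s$. Let $U_s^+=\sum_{t>s}U_t$, and define
\[\supp W=\{s\in I:U_s\neq U_s^+\},\qquad W^-=\bigoplus_{s\in I}V_s\otimes U_s^+.\]

\begin{lemma}\label{L;support}
If $W$ is stable then $|\supp W|\leq n$ and $W^-\subseteq W$. If $\delta$ is a diagonal map that vanishes on $V_s$ for all $s\in\supp W$, then $\delta W\subseteq W^-$.
\end{lemma}
\begin{proof}
Let $s<t$, let $v\in V_s$, and let $\lambda$ be a functional that vanishes on all summands but $V_t$. Then $x\mapsto\lambda(x)v$ preserves $W$, so $V_s\otimes U_t\subseteq W$. Hence $W^-\subseteq W$ and $U_t\subseteq U_s$. The $U_s$ therefore form a descending chain in $K^n$, and so $|\supp W|\leq n$. Finally $W\subseteq\bigoplus_s V_s\otimes U_s$, so $\delta W\subseteq\bigoplus_{s\notin\supp W}V_s\otimes U_s\subseteq W^-$.
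\end{proof}

We write $E(W)$ for the set of edges that occur in members of $\supp W$. So $|E(W)|\leq 2n$.

For $a,b\in K^E$ define a diagonal map $\eps_{a,b}$ that is zero on $V_0$ and is given on the other summands by
\begin{align*}
(\tau,\gamma)&\mapsto(\tau+a_e\gamma)\cdot(1,0)&&\text{on }V_e,\\
(\alpha,\tau,\gamma)&\mapsto(\tau+a_e\gamma)\cdot(b_f,1,0)&&\text{on }V_{ef}.
\end{align*}
Each $\eps_{a,b}$ is idempotent. By lemma \ref{L;support}, whether $\eps_{a,b}$ preserves a stable subspace $W$ depends only on the restrictions of $a$ and $b$ to $E(W)$.

\begin{definition}[The lattice $L_m$]
A set $F\subseteq E$ with $|F|<m$ \emph{controls} a subspace $W$ of $V^n$ if $\eps_{a,b}$ preserves $W$ whenever $a$ and $b$ are both $F$-good. We define $L_m$ to be the set of stable subspaces of $V^n$ that are controlled by some set of at most $2n$ edges.
\end{definition}

Note that if $F$ controls $W$ then so does any larger set of fewer than $m$ edges, by lemma \ref{L;good}(1).

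\begin{lemma}\label{L;control}
If $W$ is stable and is controlled by a set $F$ with $|F|\leq 4n$, then $E(W)$ controls $W$, and so $W\in L_m$.
\end{lemma}
\begin{proof}
Let $a$ and $b$ be $E(W)$-good. We have $|E(W)\cup F|\leq 6n<m$, so by lemma \ref{L;good}(2) there are $(E(W)\cup F)$-good assignments $a'$ and $b'$ that agree with $a$ and $b$ on $E(W)$. These are $F$-good, so $\eps_{a',b'}$ preserves $W$. Hence so does $\eps_{a,b}$.
\end{proof}

\begin{proposition}
$L_m$ is a sublattice of the subspace lattice of $V^n$, and it contains the frame.
\end{proposition}
\begin{proof}
Any two members of $L_m$ are controlled by a common set of at most $4n$ edges. This set controls their sum and intersection too, so lemma \ref{L;control} applies. The members of the frame are preserved by every linear map on $V$.
\end{proof}

We now define the congruence. Let $V''\subseteq V$ be the subspace on which all the $\gamma$ coordinates vanish, and let $V'\subseteq V''$ be the subspace on which all the $\tau$ coordinates vanish as well. For subspaces of $V^n$ define
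\begin{gather*}
d(W)=\dim W-\dim(W\cap (V'')^n)+\dim(W\cap (V')^n),\\
W_1\equiv W_2\iff d(W_1+W_2)=d(W_1\cap W_2).
\end{gather*}

\begin{lemma}\label{L;chart}
Let $a,b\in K^E$ and let $\eps=\eps_{a,b}$. On the lattice of subspaces of $V^n$ preserved by $\eps$, the map $W\mapsto(1-\eps)W$ is a lattice homomorphism whose kernel is $\equiv$.
\end{lemma}
\begin{proof}
If $\eps$ preserves $W$ then $W=\eps W\oplus(1-\eps)W$ and $(1-\eps)W=W\cap\ker\eps$. So the map respects both sums and intersections. On $V$, the image of $\eps$ lies in $V''$, and its kernel meets $V''$ in $V'$. Hence $W\cap(V'')^n=\eps W\oplus(W\cap(V')^n)$, and so $d(W)=\dim(1-\eps)W$. Thus $W_1\equiv W_2$ exactly when the sum and intersection of $(1-\eps)W_1$ and $(1-\eps)W_2$ have the same dimension, that is, when these subspaces are equal.
\end{proof}

\begin{proposition}\label{P;local}
The relation $\equiv$ is a congruence of $L_m$. Writing $M_m$ for the quotient, every sublattice of $M_m$ generated by $\ell$ elements, where $2n\ell<m$, is in $\sL(K)$.
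\end{proposition}
\begin{proof}
If $2n\ell<m$ then any $\ell$ members of $L_m$ are controlled by a common set. By lemma \ref{L;good}(1) some $\eps_{a,b}$ preserves them all, and so preserves every member of the sublattice they generate. By lemma \ref{L;chart}, the restriction of $\equiv$ to this sublattice is a congruence with quotient in $\sL(K)$. As $6n<m$ this applies to any three members of $L_m$. Each of the conditions defining a lattice congruence involves at most three elements, so $\equiv$ is a congruence of $L_m$.
\end{proof}

It remains to show that $M_m$ has no representation. For edges $e,f$ and vertices $u,w$ we define the following relations on $V$, identifying elements of $V_0$ with scalars.
\begin{itemize}
\item $O(c)$ holds when $c\in V_0$.
\item $P_e(c,x)$ holds when $c\in V_0$, $x\in V_{\leq e}$ and $\gamma_e(x)=c$.
\item $Q_{ef}(x,z)$ holds when $x\in V_{\leq e}$, $z\in V_{\leq ef}$, $\tau_{ef}(z)=\tau_e(x)$ and $\gamma_{ef}(z)=\gamma_e(x)$.
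\item $R_{ew}(x,(z_f)_{f\in E_w},p)$ holds when $Q_{ef}(x,z_f)$ for all $f\in E_w$, $p\in V_0$, and
\[p=k_w\tau_e(x)-\sum_{f\in E_w}\alpha_{ef}(z_f).\]
\item $S_{uf}(c,(z_e)_{e\in E_u},q)$ holds when $c,q\in V_0$, each $z_e$ is in $V_{\leq ef}$ with $\gamma_{ef}(z_e)=c$, and
\[k_uc+\sum_{e\in E_u}\tau_{ef}(z_e)=0,\qquad q=\sum_{e\in E_u}\alpha_{ef}(z_e).\]
\end{itemize}

\begin{lemma}
These are all $L_m$-relations.
\end{lemma}
\begin{proof}
Each is a subspace lying between $V_{<s_1}\times\dots\times V_{<s_r}$ and $V_{\leq s_1}\times\dots\times V_{\leq s_r}$ for suitable indices $s_i$, and so is stable. Let $\eps=\eps_{a,b}$. This map preserves each $V_{\leq s}$, kills $V_0$, sets every $\gamma$ coordinate to zero, and replaces $\tau$ by $\tau+a_e\gamma$ in both $V_e$ and $V_{ef}$. So it preserves $O$, $P_e$ and $Q_{ef}$, whatever $a$ and $b$ may be.

If $b$ satisfies the equation at $w$, then for a tuple in $R_{ew}$ we have
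\[k_w\tau_e(\eps x)-\sum_{f\in E_w}\alpha_{ef}(\eps z_f)=\Big(k_w-\sum_{f\in E_w}b_f\Big)\tau_e(\eps x)=0=\eps p.\]
So $E_w$ controls $R_{ew}$, by lemma \ref{L;good}(3).

Suppose now that $a$ satisfies the equation at $u$. If $c\in V_0$ and $\gamma_{ef}(z_e)=c$ for all $e\in E_u$, then
\begin{equation}\label{E;invariant}
k_u\,\eps c+\sum_{e\in E_u}\tau_{ef}(\eps z_e)=\sum_{e\in E_u}\big(\tau_{ef}(z_e)+a_ec\big)=k_uc+\sum_{e\in E_u}\tau_{ef}(z_e).
\end{equation}
For a tuple in $S_{uf}$ this is zero, and then $\sum_e\alpha_{ef}(\eps z_e)=b_f\sum_e\tau_{ef}(\eps z_e)=0=\eps q$. So $E_u$ controls $S_{uf}$.
\end{proof}

\begin{proposition}\label{P;collapse}
Let $h$ be a homomorphism from $L_m$ to a linear lattice that is constant on $\equiv$-classes. Then $h(O)=h(0)$.
\end{proposition}
\begin{proof}
Suppose not. By lemma \ref{L;reduced} we may assume that $h$ is a reduced homomorphism onto a lattice of permuting equivalences. Let $G$ be the group from lemma \ref{L;coord}, so $\widehat O\neq 0$. We claim that the following implications hold in $G$, for all choices of the edges and vertices.
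\begin{enumerate}
\item[(a)] $O(c)\rightarrow\exists x\,P_e(c,x)$.
\item[(b)] $P_e(c,x)\rightarrow\exists z\,Q_{ef}(x,z)$.
\item[(c)] $\bigwedge_{f\in E_w}Q_{ef}(x,z_f)\rightarrow\exists p\,R_{ew}(x,(z_f)_{f\in E_w},p)$.
\item[(d)] $\bigwedge_{e\in E_u}\big(P_e(c,x_e)\wedge Q_{ef}(x_e,z_e)\big)\rightarrow\exists q\,S_{uf}(c,(z_e)_{e\in E_u},q)$.
\item[(e)] If $R_{ew}(x_e,(z_{ef})_{f\in E_w},p_e)$ for all $e\in E_u$, and $S_{uf}(c,(z_{ef})_{e\in E_u},q_f)$ for all $f\in E_w$, then
\[k_uk_wc+\sum_{e\in E_u}p_e+\sum_{f\in E_w}q_f=0.\]
\end{enumerate}
Write any one of these as $\phi\rightarrow\psi$. The one with most variables is (e), which has at most $1+4+16+4+4=29<n$. Its conclusion says that a sum of distinct variables is zero, since $k_uk_w\in\{0,1\}$. So $\phi$ and $\phi\wedge\psi$ can be written as short formulas with the same free variables. Let $D=\phi(V)$ and $D'=(\phi\wedge\psi)(V)$. By theorem \ref{T;transfer} these are in $L_m$, and the implication holds in $G$ provided $h(D)=h(D')$. It is therefore enough to show that $D\equiv D'$.

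Clearly (a), (b) and (c) hold in $V$. So does (e), as its premise gives
\[\sum_{e\in E_u}p_e+\sum_{f\in E_w}q_f=k_w\sum_{e\in E_u}\tau_e(x_e)=-k_wk_uc.\]
Here the $\alpha$ terms cancel, and the second equality uses $\tau_e(x_e)=\tau_{ef}(z_{ef})$ and $S_{uf}$ for any one $f\in E_w$. So in these cases $D=D'$.

In case (d), $D'$ is the kernel of the functional $\lambda=k_uc+\sum_{e\in E_u}\tau_{ef}(z_e)$ on $D$. Take $a$ satisfying the equation at $u$, take any $b$, and let $\eps=\eps_{a,b}$. Then $\eps$ preserves $D$, and $\lambda\circ\eps=\lambda$ on $D$ by \eqref{E;invariant}. So $\eps$ preserves $D'$, and $(1-\eps)D\subseteq D'\subseteq D$. As $1-\eps$ is idempotent it follows that $(1-\eps)D=(1-\eps)D'$, and so $D\equiv D'$ by lemma \ref{L;chart}. This proves the claim.

Now we work in $G$. Let $c\in\widehat O$. Use (a) to choose $x_e$ for each edge $e$, and (b) to choose $z_{ef}$ for each pair of edges. Keeping these fixed, use (c) to choose $p_{ew}$ for each $e$ and $w$, and (d) to choose $q_{uf}$ for each $u$ and $f$. By (e), for all vertices $u$ and $w$ we have
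\[k_uk_wc+\sum_{e\in E_u}p_{ew}+\sum_{f\in E_w}q_{uf}=0.\]
Multiply by $\sgn(u)\sgn(w)$ and sum over all $u$ and $w$. By \eqref{E;signs}, the $p$ terms cancel for each fixed $w$, the $q$ terms cancel for each fixed $u$, and the first terms add up to $c$. So $c=0$, which contradicts $\widehat O\neq 0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{T;main}]
Take $L=L_m$ and $M=M_m$. We have $d(O)=1$, so $O\not\equiv 0$, and thus $M$ is not linear by proposition \ref{P;collapse}.

For the remaining claim we use two classical facts (see \cite[chapter 13]{CraDil73}). Every complemented modular lattice embeds in a product of subspace lattices of irreducible projective spaces \cite{Fri46}. If the subspace lattice of an irreducible projective space has length at least $4$, then it is isomorphic to the subspace lattice of a vector space over a division ring, and so is linear.

Suppose then that $M$ embeds in a complemented modular lattice. Projecting onto a suitable factor gives a homomorphism $h$ from $L$ to the subspace lattice of an irreducible projective space, constant on $\equiv$-classes, with $h(O)\neq h(0)$. So $h(A_1)\neq h(0)$. For $i>1$ we have $A_1\subseteq A_i+C_{1i}$ and $A_1\cap C_{1i}=0$, so $h(A_i)\neq h(0)$ too. As $A_i\cap(A_1+\dots+A_{i-1})=0$, the elements $h(A_1+\dots+A_i)$ form a strictly increasing chain. The target lattice therefore has length at least $n$, and so is linear. This contradicts proposition \ref{P;collapse}.
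\end{proof}

\begin{definition}[Intermediate class]
A class $\sC$ of lattices is \emph{intermediate} if it contains $\sL(K)$ for some field $K$, and each of its members either is linear or embeds in a complemented modular lattice.
\end{definition}

\begin{corollary}\label{C;classes}
No intermediate class is closed under homomorphic images. The following classes are intermediate, and so none of them is a variety:
\begin{enumerate}
\item the linear lattices,
\item the lattices that embed in the normal subgroup lattice of a group,
\item $\sL(R)$, for every ring $R$ with $0\neq 1$,
\item the lattices that embed in a complemented modular lattice.
\end{enumerate}
\end{corollary}
\begin{proof}
The first statement is immediate from theorem \ref{T;main}. In view of example \ref{E;cosets}, all that needs checking for the second is that $\sL(R)$ contains some $\sL(K)$. Let $N$ be a simple $R$-module, and let $K$ be the prime field of its division ring of endomorphisms. For any $K$-vector space $Y$, the map $W\mapsto N\otimes_K W$ embeds the subspace lattice of $Y$ in the submodule lattice of $N\otimes_K Y$.
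\end{proof}

\section{Ultraproducts and relative axiomatizability}\label{S;ultra}
By corollary \ref{C;classes}, further axioms must be added to the identities of an intermediate class in order to define it. Here we show that no finite number will do. The first proposition is known (see \cite{MakMcN77}), and the theorem after it follows the argument for posets in \cite[section 4]{Egr16}.

\begin{proposition}\label{P;ultra}
$\sL(K)$ is closed under ultraproducts. Consequently, a lattice is in $\sL(K)$ whenever all its finitely generated sublattices are.
\end{proposition}
\begin{proof}
For each $j\in J$ let $N_j$ be a lattice of subspaces of a $K$-vector space $Y_j$, and let $\mathcal U$ be an ultrafilter over $J$. Then $\prod_{\mathcal U}Y_j$ is a $K$-vector space, and by \L o\'s's theorem
\[[W]\mapsto\big\{[y]:\{j:y(j)\in W(j)\}\in\mathcal U\big\}\]
embeds $\prod_{\mathcal U}N_j$ in its subspace lattice. The second statement follows because every lattice embeds in an ultraproduct of its finitely generated sublattices.
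\end{proof}

\begin{theorem}\label{T;finite}
No intermediate class can be axiomatized by its identities together with finitely many first order sentences.
\end{theorem}
\begin{proof}
Let $\sC\supseteq\sL(K)$ be intermediate, and let $\mathcal U$ be a non-principal ultrafilter over $\{m:m>6n\}$. A sublattice of $\prod_{\mathcal U}M_m$ with $\ell$ generators embeds in an ultraproduct of $\ell$-generated sublattices of the $M_m$. All but finitely many of these are in $\sL(K)$, by proposition \ref{P;local}. So $\prod_{\mathcal U}M_m\in\sL(K)\subseteq\sC$ by proposition \ref{P;ultra}. Any finite set of sentences true throughout $\sC$ therefore holds in some $M_m$. But $M_m$ also satisfies the identities of $\sC$, being a homomorphic image of $L_m$, and $M_m\notin\sC$.
\end{proof}

To extend this to infinite theories in finitely many variables we compare $M_m$ with a linear lattice, as in the pebble game argument of \cite{CFI92}. Let $Z\subseteq K^E$ be the solution space of the homogeneous equations $\sum_{e\in E_u}a_e=0$. Let $L_m^0$ be the lattice of stable subspaces of $V^n$ that are preserved by $\eps_{a,b}$ for all $a,b\in Z$. Applying lemma \ref{L;chart} to $\eps_{0,0}$ shows that $\equiv$ is a congruence of $L_m^0$, and that the quotient $M_m^0$ is in $\sL(K)$.

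For $a,b\in K^E$ let $g_{a,b}$ be the invertible diagonal map that is the identity on $V_0$ and is given elsewhere by
\begin{align*}
(\tau,\gamma)&\mapsto(\tau-a_e\gamma,\ \gamma)&&\text{on }V_e,\\
(\alpha,\tau,\gamma)&\mapsto(\alpha+b_f\tau,\ \tau-a_e\gamma,\ \gamma)&&\text{on }V_{ef}.
\end{align*}
This map preserves $V'$ and $V''$, so it does not change $d$. For all $a',b'\in K^E$ direct substitution gives
\begin{equation}\label{E;conj}
g_{a,b}\,\eps_{a',b'}=\eps_{a+a',b+b'}\,g_{a,b}.
\end{equation}
Note also that an invertible diagonal map sends stable subspaces to stable subspaces without changing the spaces $U_s$. So it does not change $E(W)$ or $W^-$.

\begin{lemma}\label{L;twist}
Let $W$ be stable. Then $g_{a,b}W$ depends only on the restrictions of $a$ and $b$ to $E(W)$. If $a$ and $b$ are $E(W)$-good, then $W\in L_m^0$ if and only if $g_{a,b}W\in L_m$.
\end{lemma}
\begin{proof}
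If $a',b'$ agree with $a,b$ on $E(W)$, then $(g_{a',b'}-g_{a,b})W\subseteq W^-\subseteq g_{a,b}W$ by lemma \ref{L;support}. The first statement follows by symmetry.

For the second, by \eqref{E;conj} we have $W\in L_m^0$ if and only if $g_{a,b}W$ is preserved by $\eps_{a',b'}$ for all $a'\in a+Z$ and $b'\in b+Z$. By lemma \ref{L;control} we have $g_{a,b}W\in L_m$ if and only if it is preserved by $\eps_{a',b'}$ for all $E(W)$-good $a'$ and $b'$. So it suffices to show that $a+Z$, and likewise $b+Z$, has the same restrictions to $E(W)$ as the set of $E(W)$-good assignments.

Every member of $a+Z$ is $E(W)$-good. Conversely, by lemma \ref{L;good}(2) any $E(W)$-good assignment agrees on $E(W)$ with some $a'$ that has its defect at the same vertex as $a$. Then $a'-a$ satisfies the homogeneous equation at every other vertex, and so at this one too by \eqref{E;signs}. Thus $a'\in a+Z$.
\end{proof}

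\begin{theorem}
No intermediate class can be axiomatized by its identities together with a set of first order sentences using finitely many variables.
\end{theorem}
\begin{proof}
Fix $\ell\geq 3$ and let $m>2n\ell$. It is enough to show that $M_m^0$ and $M_m$ satisfy the same sentences in the variables $v_1,\dots,v_\ell$.

Say a tuple $(W_1,\dots,W_\ell)$ from $L_m^0$ \emph{matches} $(g_{a,b}W_1,\dots,g_{a,b}W_\ell)$ when $a$ and $b$ are $\bigcup_iE(W_i)$-good. The second tuple is from $L_m$ by lemma \ref{L;twist}, and the zero tuples match. We show by induction on formulas in $v_1,\dots,v_\ell$ that the $\equiv$-classes of matching tuples satisfy the same formulas in $M_m^0$ and $M_m$. This holds for equations, because $g_{a,b}$ respects sums, intersections and $d$. The Boolean connectives present no difficulty.

For a quantifier on $v_j$, suppose the $j$th entry of one of the two tuples is replaced by a new member $W$ of its lattice. Let $F=\bigcup_{i\neq j}E(W_i)$. As $|F\cup E(W)|\leq 2n\ell<m$, lemma \ref{L;good} provides $(F\cup E(W))$-good assignments $a'$ and $b'$ that agree with $a$ and $b$ on $F$. By lemma \ref{L;twist} we have $g_{a',b'}W_i=g_{a,b}W_i$ for all $i\neq j$. Replace the $j$th entry of the other tuple by $g_{a',b'}W$ or $g_{a',b'}^{-1}W$, as appropriate. By lemma \ref{L;twist} again this lies in the required lattice, and the new tuples match. This completes the induction.
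\end{proof}

Note that when $K$ is finite the lattices $M_m^0$ and $M_m$ are finite, so for classes containing such an $\sL(K)$ the theorem remains true if only finite lattices are considered. We have made no attempt to keep the examples small, and we do not know the least length of a linear lattice with a homomorphic image that is not linear.

\begin{thebibliography}{99}

\bibitem{AndBre95}
H.~Andr\'eka and D.~A. Bredikhin, The equational theory of union-free algebras of relations, \emph{Algebra Universalis} 33 (1995), 516--532.

\bibitem{CFI92}
J.-Y. Cai, M.~F\"urer and N.~Immerman, An optimal lower bound on the number of variables for graph identification, \emph{Combinatorica} 12 (1992), 389--410.

\bibitem{CraDil73}
P.~Crawley and R.~P. Dilworth, \emph{Algebraic Theory of Lattices}, Prentice-Hall, 1973.

\bibitem{CzeHut96}
G.~Cz\'edli and G.~Hutchinson, Submodule lattice quasivarieties and exact embedding functors for rings with prime power characteristic, \emph{Algebra Universalis} 35 (1996), 425--445.

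\bibitem{Egr16}
R.~Egrot, Representable posets, \emph{J. Appl. Log.} 16 (2016), 60--71.

\bibitem{FedVar98}
T.~Feder and M.~Y. Vardi, The computational structure of monotone monadic SNP and constraint satisfaction: a study through Datalog and group theory, \emph{SIAM J. Comput.} 28 (1998), 57--104.

\bibitem{Fri46}
O.~Frink, Complemented modular lattices and projective spaces of infinite dimension, \emph{Trans. Amer. Math. Soc.} 60 (1946), 452--467.

\bibitem{Hai85}
M.~Haiman, Proof theory for linear lattices, \emph{Adv. Math.} 58 (1985), 209--242.

\bibitem{Hai91}
M.~Haiman, Arguesian lattices which are not type-1, \emph{Algebra Universalis} 28 (1991), 128--137.

\bibitem{Her87}
C.~Herrmann, Frames of permuting equivalences, \emph{Acta Sci. Math. (Szeged)} 51 (1987), 93--101.

\bibitem{HutCze78}
G.~Hutchinson and G.~Cz\'edli, A test for identities satisfied in lattices of submodules, \emph{Algebra Universalis} 8 (1978), 269--309.

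\bibitem{Jon53}
B.~J\'onsson, On the representation of lattices, \emph{Math. Scand.} 1 (1953), 193--206.

\bibitem{Jon59}
B.~J\'onsson, Representation of modular lattices and of relation algebras, \emph{Trans. Amer. Math. Soc.} 92 (1959), 449--464.

\bibitem{MakMcN77}
M.~Makkai and G.~McNulty, Universal Horn axiom systems for lattices of submodules, \emph{Algebra Universalis} 7 (1977), 25--31.

\bibitem{Rot97}
G.-C. Rota, The many lives of lattice theory, \emph{Notices Amer. Math. Soc.} 44 (1997), 1440--1445.

\bibitem{Tse68}
G.~S. Tseitin, On the complexity of derivation in propositional calculus, in \emph{Studies in Constructive Mathematics and Mathematical Logic, Part II}, Consultants Bureau, 1970, 115--125.

\bibitem{Whi46}
P.~M. Whitman, Lattices, equivalence relations, and subgroups, \emph{Bull. Amer. Math. Soc.} 52 (1946), 507--522.

\end{thebibliography}

\end{document}
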